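\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}

\title{Wild Attractors for Critical Circle Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that critical coverings of the circle can have wild attractors. For every irrational $\rho$ of bounded type and every sufficiently large odd $\ell$ there is a real-analytic covering of degree $2$, conjugate to the doubling map and with a single critical point of order $\ell$, under which Lebesgue almost every orbit converges to a Cantor set with rotation number $\rho$. It follows that two increasing analytic branches can have a non-escaping Cantor set of positive length, which answers a question of Levin and \'Swi\c{a}tek. The drift of our coverings tends to infinity with $\ell$, whereas for Fibonacci coverings it has a finite limit. This happens even for the golden mean, once the critical point is moved to a different point of the Cantor set.
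\end{abstract}

\section{Introduction.}

A wild attractor of a one-dimensional map is an invariant Cantor set which attracts a set of positive Lebesgue measure, although a topologically generic orbit does not converge to it. The question whether such sets exist goes back to Milnor~\cite{milnor}. Bruin, Keller, Nowicki and van Strien~\cite{bkns} found them for Fibonacci unimodal maps with a critical point of high order, by showing that a random walk on the scales around the critical point drifts inward. Other unimodal combinatorics were treated in~\cite{bruin,ac}, an explicit order was obtained with computer assistance in~\cite{dg}, and a bimodal example appears in~\cite{ji}. In all these works the attractor contains a turning point.

A critical covering of the circle has no turning points. Levin and \'Swi\c{a}tek~\cite{drift} gave the existence problem for this class an elementary form. Take two disjoint subintervals of an interval $I$, and map each onto $I$ by an increasing $C^2$ map. Can the points that never escape form a Cantor set of positive length? They examined the natural candidate, the Fibonacci covering of~\cite{univ}, and proved that its drift has a finite limit as the order of the critical point grows. So raising the order does not by itself produce an attractor there, and a numerical estimate announced in~\cite{sem} indicates that the limit has the unfavorable sign. The smooth coverings with a singular physical measure constructed in~\cite{gunawan} involve a flat critical point.

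In this paper we answer the question affirmatively, with analytic maps. We show that every rotation set of bounded type is the wild attractor of a covering with one non-flat critical point. We know of no earlier covering with non-flat critical points and a wild attractor.

The probabilistic scheme is that of~\cite{bkns}. A step of the walk loses at most one level, while Koebe's principle gives a gain of $k$ levels with probability at least of order $1/k$. The work lies in proving geometric bounds which are uniform in the order $\ell$. We do not use a fixed point of renormalization. Instead, we estimate the geometry polynomially in terms of the widths of the nearby annuli around the critical point, and then find that these widths are bounded by a multiple of their own logarithm. The nest of intervals is the generalized renormalization of~\cite{lm}, and the first estimate is a version of the classical shortest interval argument, see~\cite{ms,sv}.

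\paragraph{The class of dynamics.}
Let $\TT=\RR/\ZZ$ and $D(x)=2x$. For odd $\ell\ge 3$, let $\cS_\ell$ be the set of $C^3$ maps $f:\TT\to\TT$ such that
\begin{itemize}
\item $h\circ f=D\circ h$ for an orientation preserving homeomorphism $h$,
\item $f(x)=f(0)+\eta(x)^\ell$ near $0$, where $\eta$ is a $C^3$ diffeomorphism and $\eta(0)=0$,
\item away from $0$, the derivative of $f$ is positive and its Schwarzian derivative is non-positive.
\end{itemize}
The combinatorics of $f$ is determined by its \emph{critical angle} $h(0)$.

\begin{defi}\label{defi:adm}
Let $A\ge2$. A sequence $(a_n)_{n\ge0}$ is \emph{$A$-admissible} if $a_n\in\{0\}\cup\{2,\dots,A\}$ and at most $A$ consecutive terms vanish. Put $b_n=1$ if $a_n=0$, and $b_n=a_n-1$ otherwise. Define binary words by $u_0=0$, $v_0=1$ and
\begin{equation}\label{equ:words}
u_{n+1}=u_nv_n^{a_n},\qquad v_{n+1}=u_nv_n^{b_n}.
\end{equation}
The point of $\TT$ with binary expansion $\lim u_n$ is called an \emph{$A$-admissible angle}.
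\end{defi}

The frequencies of the digit $1$ in $u_n$ and $v_n$ are Farey neighbors. The intervals between them are nested, and both endpoints move whenever $a_n\neq0$. So they shrink to an irrational number $\rho$. From~\cite[Chapter 2]{lothaire} and~\cite{bs} we take the following.

\begin{fact}\label{fact:sturm}
The substitutions in~(\ref{equ:words}) are Sturmian, so $\lim u_n$ is a Sturmian sequence of frequency $\rho$. The angles with such expansions form a Cantor set $\Omega_\rho$. On this set $D$ is minimal, uniquely ergodic, of zero entropy, and semi-conjugate to the rotation by $\rho$.
\end{fact}

\paragraph{The results.}
\begin{theo}\label{theo:main}
For every $A\ge2$ there is $\ell_0$ with the following property. If $\ell\ge\ell_0$ is odd and $f\in\cS_\ell$ has an $A$-admissible critical angle, then $\Omega=\omega(0)$ is a Cantor set of zero length, and $\omega(x)=\Omega$ for Lebesgue almost every $x\in\TT$.
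\end{theo}

Since $f$ is conjugate to $D$, a residual set of points has dense orbits. Thus $\Omega$ is a wild attractor.

\begin{coro}\label{coro:rho}
Let $\rho\in(0,1)$ be irrational with bounded partial quotients. For every sufficiently large odd $\ell$ there is $\alpha$ such that the covering
\begin{equation}\label{equ:family}
f_\alpha(x)=\alpha+2\,\frac{\int_0^x\sin^{\ell-1}(\pi t)\,dt}{\int_0^1\sin^{\ell-1}(\pi t)\,dt}\pmod 1
\end{equation}
is conjugate to $D$ and has a wild attractor which corresponds to $\Omega_\rho$. Almost every orbit is equidistributed with respect to the unique invariant measure on this attractor.
\end{coro}

\begin{coro}\label{coro:fat}
There are two disjoint closed subintervals of $(0,1)$, and increasing real-analytic maps of each of them onto $[0,1]$, whose non-escaping set is a Cantor set of positive length. One map is a diffeomorphism and the other has one critical point.
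\end{coro}

\section{Induced Dynamics and Distortion}\label{sec:induced}

We fix $A$ and a map $f\in\cS_\ell$ with an $A$-admissible critical angle. By Fact~\ref{fact:sturm}, $\Omega=h^{-1}(\Omega_\rho)$ is a minimal Cantor set containing $0$. The symbol $(x,y)$ denotes the open interval between $x$ and $y$, in either order.

\subsection{The nest and its properties.}
Let $I_0$ be the circle with the fixed point $h^{-1}(0)$ removed, viewed as a real interval containing $0$. A \emph{cylinder} of length $m$ is a component of $f^{-m}(I_0)$. Two cylinders are nested or disjoint, and their diameters tend to $0$ uniformly as the length grows. Let $I_1$ and $J_0$ be the cylinders of the digits $0$ and $1$, and let $C_0$ and $V_0$ be the restrictions of $f$ to them.

Suppose that $I_{n+1},J_n\subset I_n$ are disjoint, and that increasing homeomorphisms $C_n:I_{n+1}\to I_n$ and $V_n:J_n\to I_n$ are given. Define
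\begin{equation}\label{equ:branches}
C_{n+1}=V_n^{a_n}\circ C_n:\ I_{n+2}\to I_{n+1},\qquad
V_{n+1}=V_n^{b_n}\circ C_n:\ J_{n+1}\to I_{n+1},
\end{equation}
where $I_{n+2}$ and $J_{n+1}$ are the preimages of $I_{n+1}$ under these compositions. We write $g_n$ for the map with branches $C_n$ and $V_n$, and $p_n,q_n$ for the lengths of the words $u_n,v_n$.

\begin{lem}\label{lem:nest}
\begin{enumerate}
\item The $I_n$ are cylinders which contain $0$ and shrink to it. The maps $C_n=f^{p_n}$ and $V_n=f^{q_n}$ are branches of the first return map to $I_n$. Both $V_n$ and $f^{p_n-1}:f(I_{n+1})\to I_n$ are diffeomorphisms.
\item The critical orbit meets $I_n$ only in $I_{n+1}\cup J_n$, and it meets both intervals.
\item Let $s_n=\pm$ be the side of $0$ on which $J_n$ lies. Then $s_{n+1}=s_n$ if $a_n=0$, and $s_{n+1}=-s_n$ otherwise. If $k\ge n$ is the first index with $a_k\ne0$, then $C_n(0)\in J_k$. In particular, $C_n(0)$ is on the side $s_n$.
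\item The ratio of $p_n$ and $q_n$ is at most $A+1$. When $n$ grows by $1$, $\max(p_n,q_n)$ grows by a factor of at most $A+1$. When $n$ grows by $A+1$, $\min(p_n,q_n)$ at least doubles.
\end{enumerate}
\end{lem}
\begin{proof}
By induction, $C_n$ and $V_n$ follow the itineraries $u_n$ and $v_n$. They are first returns because the intermediate images in~(\ref{equ:branches}) lie in $J_n$. Itineraries of points of $I_{n+1}$ begin with $u_n$, so the nest shrinks to $0$. This point is never an endpoint, since its angle is not dyadic. Intermediate images of a first return branch avoid $I_n\ni0$, which completes the first claim.

For large $m$, the map $C_m$ is a long composition of the branches of $g_n$ which uses both of them. This gives the second claim.

If $a_n=0$, the increasing map $C_n$ sends $I_{n+2},J_{n+1}$ onto $I_{n+1},J_n$. If $a_n\ge2$, the increasing map $V_n^{a_n-1}\circ C_n$ sends $J_{n+1}$ onto $I_{n+1}$ and $I_{n+2}$ into $J_n$. This determines the sides, and $C_n(0)=C_k(0)\in J_k$ by~(\ref{equ:branches}).

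The last claim follows from~(\ref{equ:words}), since $q_{n+1}<p_{n+1}\le2q_{n+1}$ whenever $a_n\ne0$.
\end{proof}

\subsection{The Markov structure.}
Apart from endpoints, $I_n\setminus(I_{n+1}\cup J_n)$ consists of three open intervals, the \emph{gaps} of level $n$. They may be empty for the first few $n$. We name them so that, going toward the side $s_n$, the interval $I_n$ reads
\[ F_n,\quad I_{n+1},\quad M_n,\quad J_n,\quad B_n. \]
The gaps are disjoint from the critical orbit.

If $a_n=0$, then $C_n$ maps $F_{n+1},M_{n+1},B_{n+1}$ onto $F_n,M_n,B_n$, respectively. If $a=a_n\ge2$, we substitute the list above repeatedly into $J_n=V_n^{-1}I_n$. Up to finite sets, this gives
\begin{equation}\label{equ:gaps}
\begin{aligned}
C_n(B_{n+1})&=\textstyle\bigcup_{j=0}^{a-1}V_n^{-j}F_n\ \cup\ \bigcup_{j=0}^{a-2}V_n^{-j}(I_{n+1}\cup M_n),\\
C_n(M_{n+1})&=V_n^{-(a-1)}M_n\ \cup\ V_n^{-a}F_n,\\
C_n(F_{n+1})&=\textstyle V_n^{-a}(M_n\cup J_n)\ \cup\ \bigcup_{j=0}^{a}V_n^{-j}B_n .
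\end{aligned}
\end{equation}

\begin{defi}\label{defi:states}
The \emph{states} of level $n$ are the intervals $I_n,J_n,F_n,M_n,B_n$. Up to a countable set, each state is divided into \emph{pieces}, and each piece is mapped diffeomorphically onto a state, as follows.
\begin{itemize}
\item The pieces of $I_n$ are $J_k,F_k,M_k,B_k$ with $k\ge n$, and the map is the identity.
\item The state $J_n$ is a single piece, mapped by $V_n$ onto $I_n$.
\item If $a_n=0$, a gap of level $n+1$ is a single piece, mapped by $C_n$. Otherwise its pieces are the intervals $C_n^{-1}V_n^{-j}X$ read from~(\ref{equ:gaps}), mapped by $V_n^j\circ C_n$ onto $X$.
\end{itemize}
\end{defi}

A transition lowers the level by at most $1$. Put $L=2A+4$. From any state, a state of type $I$ can be reached in at most $L-1$ transitions. Indeed, by~(\ref{equ:gaps}), at most $A+1$ transitions lead from type $M$ to type $F$, from type $F$ to type $J$, and from type $B$ to type $I$.

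\subsection{Distortion in the logarithmic coordinate.}
We recall Koebe's principle from~\cite[Section IV.1]{ms}.

\begin{fact}\label{fact:koebe}
Let $f^m$ be a diffeomorphism on an interval $W$, with inverse $\psi$. Then $(\psi')^{-1/2}$ is concave. Suppose that $U\subset W$ is an interval and that both components of $f^m(W\setminus U)$ have length at least $\delta|f^m(U)|$. Then the distortion of $f^m$ on $U$ is at most $(1+1/\delta)^2$, and both components of $W\setminus U$ have length at least $\delta^2(1+2\delta)^{-1}|U|$.
\end{fact}

On each side of $0$ we use the coordinate $\ell\log|x|$. The length of an interval $X$ in this coordinate is its \emph{log-length}, denoted by $\|X\|$. For a map $\psi$ we put
\[ \dot\psi(y)=|y\psi'(y)|/\ell,\qquad \cD\psi(y)=|y\psi'(y)/\psi(y)| . \]
These are the derivatives of $\psi$ when the logarithmic coordinate is used in the domain only, and in both the domain and the range. Let $\xi(x)=|f(x)-f(0)|$. In a neighborhood of $0$, which depends on $f$,
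\begin{equation}\label{equ:xi}
\tfrac12\le\frac{d\log\xi(x)}{d(\ell\log|x|)}\le2 .
\end{equation}

\begin{lem}\label{lem:koebe}
Let $\psi$ be an inverse branch of an iterate of $f$ which is a diffeomorphism on $(0,y^*)$. Take $y,y'$ in this interval with $|y|<|y'|$, and put $t=\|(y,y')\|$ and $\sigma=\|(y',y^*)\|$. Then
\[ e^{-t/\ell}\le\frac{\dot\psi(y')}{\dot\psi(y)}\le e^{t/\ell}\Bigl(1+\frac t\sigma\Bigr)^2 . \]
\end{lem}
\begin{proof}
Assume $y^*>0$. Since $(\psi')^{-1/2}$ is positive and concave on $(0,y^*)$,
\[ \Bigl(\frac y{y'}\Bigr)^2\le\frac{\psi'(y')}{\psi'(y)}\le\Bigl(\frac{y^*-y}{y^*-y'}\Bigr)^2
=\Bigl(\frac{1-e^{-(t+\sigma)/\ell}}{1-e^{-\sigma/\ell}}\Bigr)^2\le\Bigl(1+\frac t\sigma\Bigr)^2 . \]
Now multiply by $y'/y=e^{t/\ell}$.
\end{proof}

\section{The Drift}\label{sec:drift}

Choose a point in some $I_N$ at random with respect to Lebesgue measure, and apply the transitions of Definition~\ref{defi:states}. This produces a random sequence of states. The points with a given finite history form an interval, which an iterate of $f$ maps diffeomorphically onto the current state.

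\begin{theo}\label{theo:drift}
There are $c>0$ and $\ell_1$, depending only on $A$, with the following property. Let $\ell\ge\ell_1$. There is $n_0=n_0(f)$ such that, conditionally on any history which ends at a level greater than $n_0+L$, the change $Y$ of the level in the next $L$ transitions satisfies
\[ Y\ge-L,\qquad \PP(Y\ge k-L)\ge c/k\quad\text{for }1\le k\le\ell . \]
In particular, the conditional expectation of $Y$ is at least $c\log\ell-L$.
\end{theo}

\subsection{A conditional proof of Theorem~\ref{theo:drift}.}
The geometric input is the next proposition, which is proved in Section~\ref{sec:uniform}.

\begin{prop}\label{prop:bounds}
There are $K\ge1$ and $\ell_1$, depending only on $A$, such that for $\ell\ge\ell_1$ and $n\ge n_0(f)$:
\begin{enumerate}
\item the gaps of level $n$, their pieces, the intervals $V_n^{-1}F_n$ and $V_n^{-1}B_n$, and both components of $I_n\setminus I_{n+1}$ have log-lengths between $1/K$ and $K$;
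\item the ratio of the lengths of the two components of $I_n\setminus\{0\}$ is at most $K$.
\end{enumerate}
\end{prop}

Fix a history ending in a state $X$ of level $n>n_0$, and let $\psi$ be the corresponding inverse branch. The conditional probability of a subset of $X$ is proportional to the length of its image under $\psi$. Since $f$ is a covering, $\psi$ extends diffeomorphically across any adjacent interval which is free of the critical orbit.

\paragraph{Gaps.}
Let $X$ be a gap. Its endpoints lie in $\partial I_n$, $\partial I_{n+1}$ or $\partial J_n$. So each of them is adjacent to one of the intervals
\[ F_{n-1},\quad M_{n-1},\quad F_{n+1},\quad B_{n+1},\quad V_n^{-1}F_n,\quad V_n^{-1}B_n , \]
lying outside $X$. These intervals are free of the critical orbit. On a range of log-length at most $3K$, ratios of lengths and of log-lengths agree up to a factor $e^{3K}$. By Proposition~\ref{prop:bounds} and Fact~\ref{fact:koebe}, the distortion of $\psi$ on $X$ is bounded in terms of $A$. Hence each piece of $X$ has conditional probability at least $c_1=c_1(A)>0$.

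\paragraph{Central intervals.}
Let $X=I_n$. Then $\psi$ extends over $F_{n-1}$ and $M_{n-1}$, so by a log-length of at least $\sigma=1/K$ beyond each endpoint. Let $1\le k\le\ell$ and $s=Kk$.

Consider one side of $0$, with endpoint $x\in\partial I_n$. Choose $y\in(0,x)$ with $\|(y,x)\|=s$. Then $(0,y)\subset I_{n+k}$, and Lemma~\ref{lem:koebe} gives
\begin{align*}
|\psi((y,x))|&\le e^{K}\dot\psi(y)\int_0^s\Bigl(\frac{s+\sigma}{s+\sigma-t}\Bigr)^2dt\le\frac{4e^Ks^2}{\sigma}\,\dot\psi(y),\\
|\psi((0,y))|&\ge e^{-K}\dot\psi(y)\int_0^s\Bigl(1+\frac t{s+\sigma}\Bigr)^{-2}dt\ge\frac{e^{-K}s}{4}\,\dot\psi(y).
\end{align*}
This holds on both sides. So the next level is at least $n+k$ with conditional probability at least $c_2/k$, where $c_2=c_2(A)>0$.

\paragraph{Proof of Theorem~\ref{theo:drift}.}
With conditional probability at least $c_1^L$, a state of type $I$ is reached within $L-1$ transitions. The next transition then gains at least $k$ levels with probability at least $c_2/k$. No transition loses more than one level. So we may take $c=c_1^Lc_2$. \qed

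\subsection{Proof of Theorem~\ref{theo:main}.}

\paragraph{A set of positive measure.}
Choose an integer $m=m(A)>L$ with $c\log m\ge L+1$, and let $\ell\ge\ell_0:=\max(\ell_1,m)$. Let $\lambda_j$ be the level after $jL$ transitions. Put $Z_j=\min(\lambda_j-\lambda_{j-1},m-L)$ if $\lambda_0,\dots,\lambda_{j-1}$ all exceed $n_0+L$. Otherwise stop the process and put $Z_j=1$.

The variables $Z_j$ take values in $[-L,m-L]$. By Theorem~\ref{theo:drift}, their conditional expectations given the past are at least $c\sum_{k\le m}1/k-L\ge1$. The Azuma--Hoeffding inequality gives
\[ \PP\bigl(Z_1+\dots+Z_j\le j/2-t\bigr)\le\exp\Bigl(-\frac{j+4t}{8m^2}\Bigr). \]
Fix $t$ so large that these bounds sum over $j\ge1$ to less than $1$, and start from $N>n_0+L+t$. On a set $E\subset I_N$ of positive measure, the process never stops and $\lambda_j\ge N-t+j/2$ for all $j$.

At least every second transition applies a positive iterate of $f$. During a branch of $g_n$, the orbit runs through the cylinders $f^i(I_{n+1})$, $i\le p_n$, or $f^i(J_n)$, $i\le q_n$. They meet $\Omega$, and their lengths as cylinders are at least that of $I_n$. So their diameters tend to $0$ as $n\to\infty$. Therefore $\omega(x)\subset\Omega$ for $x\in E$.

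\paragraph{Full measure.}
The set $\cB=\{x:\omega(x)\subset\Omega\}$ is completely invariant and has positive measure. Every arc is mapped onto $\TT$ by some iterate of $f$, so $\cB$ has positive measure in every arc.

Let $x\notin\cB$. Choose an arc $W$ which the orbit of $x$ visits infinitely often and whose closure is disjoint from $\Omega$. The corresponding pullbacks of $W$ shrink to $x$, and they have bounded distortion by Fact~\ref{fact:koebe}. So $x$ is not a density point of $\TT\setminus\cB$. Hence $\cB$ has full measure. By minimality, $\omega(x)=\Omega$ for $x\in\cB$.

\paragraph{Length of the attractor.}
By Proposition~\ref{prop:bounds}, for large $n$ the gaps $F_{n-1}$, $M_{n-1}$ and $F_n$ are longer than a fixed multiple of $|I_n|$; the multiple may depend on $\ell$. For $x\in\Omega$, the first entry into $I_n$ maps a cylinder around $x$ diffeomorphically onto $I_n$. Its inverse extends over $F_{n-1}$ and $M_{n-1}$, so the distortion is bounded independently of $n$. The preimage of $F_n$ misses $\Omega$. Thus $\Omega$ has no density points. \qed

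\subsection{Proofs of the corollaries.}

\paragraph{Choice of the angle.}
Given $\rho$, put $x_0=\rho/(1-\rho)$ and define
\[
\begin{array}{lll}
a_n=0, & x_{n+1}=x_n/(1-x_n), & \text{if }x_n<1,\\[2pt]
a_n=\lfloor x_n\rfloor+1, & x_{n+1}=1/(x_n-\lfloor x_n\rfloor)-1, & \text{if }x_n>1.
\end{array}
\]
By induction, $\rho$ is the frequency of the digit $1$ in a mixture of $u_n$ and $v_n$ in the proportion $1:x_n$. So it lies in all the Farey intervals.

In terms of continued fractions, the second rule sends $[k_0;k_1,k_2,\dots]$ to $[k_1-1;k_2,\dots]$. The first rule, applied $k_1$ times, sends $[0;k_1,k_2,\dots]$ to $[k_2;k_3,\dots]$. If $\rho$ has bounded partial quotients, then so has $x_0$, and $(a_n)$ is $A$-admissible for some $A$. Let $\theta\in\Omega_\rho$ be the resulting angle.

\paragraph{Choice of the parameter.}
With $k=\ell-1$, the Schwarzian derivative of~(\ref{equ:family}) is $-k\pi^2\sin^{-2}(\pi x)-\frac12k^2\pi^2\cot^2(\pi x)<0$. For the lift of $f_\alpha$, the limit $h_\alpha=\lim2^{-n}f_\alpha^n$ is a non-decreasing semi-conjugacy to $D$. It depends continuously on $\alpha$, and $h_{\alpha+1}=h_\alpha+1$. So we can choose $\alpha$ with $h_\alpha(0)=\theta$.

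It remains to see that $h_\alpha$ is injective. A non-degenerate fiber which is not eventually periodic would be a wandering interval. These do not exist for $C^2$ circle maps with non-flat critical points~\cite[Chapter IV, Theorem A]{ms}.

Suppose that $P$ is a non-degenerate fiber of period $r$. Its orbit avoids $0$, since $\theta$ is not periodic. The endpoints of $P$ are fixed by $f_\alpha^r$ and repel from outside, so the derivative there is at least $1$. As the Schwarzian derivative is negative, $(f_\alpha^r)'>1$ inside $P$. This contradicts $f_\alpha^r(P)=P$.

Hence $f_\alpha\in\cS_\ell$. Corollary~\ref{coro:rho} now follows from Theorem~\ref{theo:main} and the unique ergodicity of $\Omega_\rho$. \qed

\paragraph{Proof of Corollary~\ref{coro:fat}.}
Take such a map $f_\alpha$, and rescale $g_{n_0}$ so that its range is $[0,1]$. The gaps of level $n_0$ are non-degenerate, and cylinders shrink to points. So the non-escaping set is a Cantor set. For points of $E$, every transition is a composition of branches of $g_{n_0}$. Hence this Cantor set contains the rescaled set $E$. \qed

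\section{Uniform Estimates}\label{sec:uniform}

\paragraph{Conventions.}
In this section, \emph{bounded} means bounded in terms of $A$ alone. A point or an interval is \emph{near level $n$} if it lies in $I_{n-k}\setminus I_{n+k}$ with $k$ bounded. The level $n$ is taken large, depending on $f$, so that~(\ref{equ:xi}) applies.

Let $w_n$ be the larger of the log-lengths of the two components of $I_n\setminus I_{n+1}$. We do not yet know that these numbers are bounded. Put
\[ w_{n,R}=\max_{|k-n|\le R}w_k,\qquad Q_{n,R}=(2+w_{n,R})\exp(w_{n,R}/\ell). \]
We write $x\preceq y$ if $x\le Q_{n,R}^R\,y$ for some bounded $R$. Such estimates can be multiplied together a bounded number of times, and a bounded shift of $n$ does not affect them. For an interval $X$ near level $n$,
\begin{equation}\label{equ:near}
\|X\|\preceq1,\qquad e^{\|X\|/\ell}\preceq1 .
\end{equation}

\subsection{Space on both sides of the critical point.}

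\begin{lem}\label{lem:space}
Let $R_0=2A+2$. Both components of $I_{n-R_0}\setminus I_{n+1}$ have log-length $\succeq1$.
\end{lem}
\begin{proof}
Put $p=p_n$ and $U_i=f^i(I_{n+1})$ for $0\le i\le p$. Since $C_n$ is a first return, the intervals $U_1,\dots,U_p=I_n$ are pairwise disjoint. Let $U_j$ be the shortest of them, and let $W_j$ be the concentric open interval of twice its length. For $0\le i\le j$, let $W_i$ be the component of $f^{-(j-i)}(W_j)$ which contains $U_i$. We call the two components of $W_i\setminus U_i$ its \emph{wings}.

The interval $W_j$ contains no $U_k$ with $1\le k\le p$ and $k\ne j$. Let $i<j$ and $0\le k<p$. Since $U_p\supset U_0$, the set $f^{j-i}(U_k)$ contains $U_{k'}$, where $1\le k'\le p$ and $k'\equiv k+j-i\pmod p$. Therefore
\begin{equation}\label{equ:star}
U_k\not\subset W_i\qquad\text{for }0\le i<j,\quad 0\le k<p,\quad k\ne i .
\end{equation}

Call $i<j$ \emph{critical} if $0\in W_i$. The last two indices $m<n$ with $a_m\ne0$ satisfy $m\ge n-R_0$, and their intervals $J_m$ lie on opposite sides of $0$. Each of these $J_m$ contains two of the intervals $U_k$ with $0<k<p$, namely $C_m(I_{n+1})$ and $V_m(C_m(I_{n+1}))$. By~(\ref{equ:star}), $W_i\subset I_{n-R_0}$ for every critical $i$, including $i=0$.

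If $i>0$ is critical, then by~(\ref{equ:star}) an endpoint of $W_i$ lies in $U_0$. At a later critical time $i'$, the corresponding endpoint lies in $U_{i'-i}$, which is disjoint from $I_n$. So there are at most two positive critical times.

We claim that both wings of $W_1$ have length $\succeq|U_1|$. This property holds for $W_j$. By Fact~\ref{fact:koebe}, it is preserved under the pullback along each stretch of non-critical times. It remains to pass from $i+1$ to a critical $i>0$.

Say that $U_i=(x_1,x_2)$ and the outer wing is $(x_2,x_3)$, with $0<x_1<x_2<x_3$. The interval $U_i$ is near level $n$. The inner wing contains $(0,x_1)$, and $x_1\succeq|U_i|$ by~(\ref{equ:near}). For the outer wing we know that
\[ \xi(x_3)-\xi(x_2)\ge\delta\bigl(\xi(x_2)-\xi(x_1)\bigr) \]
with some $\delta\le1$, $\delta\succeq1$. By~(\ref{equ:xi}),
\[ 2\|(x_2,x_3)\|\ge\log\Bigl(1+\delta\bigl(1-e^{-\|U_i\|/2}\bigr)\Bigr)\ge\frac\delta2\cdot\frac{\|U_i\|}{2+\|U_i\|}\succeq\|U_i\| . \]
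Also $(x_3-x_2)/(x_2-x_1)\ge\|(x_2,x_3)\|/\|U_i\|$. This proves the claim.

Finally, $f(0)\in U_1$. So on each side of $0$, the value of $\xi$ at the endpoint of $W_0$ is at least $1+\delta'$ times its value at the endpoint of $I_{n+1}$, where $\delta'\succeq1$. The lemma follows from~(\ref{equ:xi}) and $W_0\subset I_{n-R_0}$.
\end{proof}

\subsection{Cutting times.}
Write $d_m=f^m(0)$. We call $m\ge1$ a \emph{cutting time} if $f^m$ maps some interval $(0,z_m)$ diffeomorphically onto $(d_m,0)$. Let $\psi_m$ be the inverse branch of $f^{m-1}$ with $\psi_m(d_m)=f(0)$. It is a diffeomorphism on a maximal interval $(0,d_m^*)\subset I_0$, which contains $d_m$ because $0$ is not periodic.

We say that $f^m$ is a \emph{regular step} at a point $x$ close to $0$ if $f(x)=\psi_m(y)$ for some $y\in(0,d_m^*)$. In particular, $y=f^m(x)$ is on the same side of $0$ as $d_m$. Put
\[ E_m(y)=\frac{|\psi_m(y)-\psi_m(d_m)|}{\dot\psi_m(y)} . \]
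The numerator equals $\xi(x)$. So~(\ref{equ:xi}) gives, for a regular step,
\begin{equation}\label{equ:step}
\tfrac12E_m(y)\le\cD f^m(x)\le2E_m(y).
\end{equation}
With $t=\|(y,d_m)\|$, the lower bound in Lemma~\ref{lem:koebe} yields
\begin{equation}\label{equ:mono}
E_m(y)\ge te^{-t/\ell}\ \text{ if }|y|<|d_m|,\qquad E_m(y)\le te^{t/\ell}\ \text{ if }|y|>|d_m| .
\end{equation}

We need an upper bound for $|y|<|d_m|$ as well. Koebe's principle gives one only if $d_m^*$ is far enough from $d_m$, and Lemma~\ref{lem:space} does not guarantee this. The next lemma shows that the singularity at $d_m^*$ is too mild to matter.

\begin{lem}\label{lem:cut}
Let $m$ be a cutting time such that $m/p_n$ is bounded and $d_m$ is near level $n$. Then $E_m(y)\preceq\|(y,d_m)\|$ for every $y\in(0,d_m^*)$ near level $n$.
\end{lem}
\begin{proof}
By~(\ref{equ:mono}) we may assume that $y\in(0,d_m)$. Let $k$ be the largest index with $d_m\in I_k$, and put $I^*=I_{k-1-R_0}$.

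Suppose that $d_m^*\in I^*$. Then the pullback of $d_m^*$ along the branch hits $0$, so $d_m^*=d_{m'}$ for some $0<m'<m$. The pullback of $(0,d_{m'})$ by $m'$ iterates is an interval with an endpoint at $0$. Thus $m'$ is a cutting time, which we call the \emph{parent} of $m$. On $(0,d_{m'})$ we have a factorization
\begin{equation}\label{equ:parent}
\psi_m=\zeta\circ\varphi,\qquad \varphi:(0,d_{m'})\to(0,z_{m'}),
\end{equation}
where $\varphi$ inverts $f^{m'}$, and $\zeta$ is a diffeomorphic inverse branch of $f^{m-m'-1}$ on $(0,z_{m'})$.

Passing to parents repeatedly, we get $m=m_0>m_1>\dots>m_r$, where all $d_{m_i}\in I^*$ and $d_{m_r}^*\notin I^*$. These are distinct visits of the critical orbit to $I^*$ up to time $m$. So $r$ is bounded by Lemma~\ref{lem:nest}. The closures of the intervals $(d_{m_i},d^*_{m_i})$ cover a component of $I^*\setminus I_k$. By Lemma~\ref{lem:space}, one of these intervals has log-length $\succeq1$. For that $m_i$, the desired estimate follows from the upper bound in Lemma~\ref{lem:koebe}.

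It is now enough to show that the estimate at $y$ passes from a parent $m'$ to its child $m$. Use~(\ref{equ:parent}), and put
\[ x=\varphi(y),\qquad x'=\varphi(d_m)=d_{m-m'},\qquad t=\|(y,d_m)\|,\qquad\delta=\|(y,d_{m'})\| . \]
We have $x'\in(0,x)$, and the interval $(x',x)$ is near level $n$. Indeed, it lies in the component of $f^{-m'}(I^*)$ around $0$, which is a cylinder inside $I^*$. Also $x'\notin I_i$ as soon as $p_i>m$, and this holds for some $i$ with $i-n$ bounded.

By the lower bound in Lemma~\ref{lem:koebe},
\[ |\psi_m(y)-\psi_m(d_m)|=|\zeta(x)-\zeta(x')|\preceq\dot\zeta(x)\,\|(x',x)\| . \]
By~(\ref{equ:step}) and the estimate for $m'$,
\[ \dot\psi_m(y)=\dot\zeta(x)\,\cD\varphi(y)\ge\frac{\dot\zeta(x)}{2E_{m'}(y)}\succeq\frac{\dot\zeta(x)}\delta . \]
Hence $E_m(y)\preceq\delta\,\|(x',x)\|$.

If $t\ge\delta/2$, we are done, since $\|(x',x)\|\preceq1$. If $t<\delta/2$, every point of $(y,d_m)$ is at logarithmic distance at least $\delta/2$ from $d_{m'}$. Then~(\ref{equ:step}) and~(\ref{equ:mono}) give $\cD\varphi\preceq1/\delta$ on that interval. So $\|(x',x)\|\preceq t/\delta$, and again $E_m(y)\preceq t$.
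\end{proof}

\subsection{Derivatives of the return branches.}
A regular step lands on one prescribed side of $0$. The combinatorics lets us reach either side by a bounded number of such steps.

\begin{lem}\label{lem:lip}
If $x\in I_{n+1}\cup J_n$ is non-zero and $g_n(x)$ is near level $n$, then $\cD g_n(x)\preceq1$.
\end{lem}
\begin{proof}
For $0\le i\le\max(a_k-1,0)$, put $G_{k,i}=V_k^i\circ C_k$. This is a homeomorphism from a neighborhood of $0$ onto $I_k$, and it is the composition of $f$ with a diffeomorphism. So its order as an iterate of $f$ is a cutting time. By Lemma~\ref{lem:nest} and~(\ref{equ:branches}), its critical value is near level $k$ and on the side $s_k$. Hence $G_{k,i}$ is a regular step at every point which it maps to the side $s_k$. By Lemma~\ref{lem:cut} and~(\ref{equ:step}), $\cD G_{k,i}\preceq1$ at such a point, provided that $|k-n|$ is bounded and the image is near level $n$.

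Since $b_k\ge1$, on $J_{k+1}$ we have
\begin{equation}\label{equ:factor}
V_{k+1}=V_k\circ G_k,\qquad G_k:=G_{k,b_k-1},\qquad G_k(J_{k+1})\subset J_k .
\end{equation}
So $G_k$ is a regular step at every point of $J_{k+1}$.

Let $x\in J_n$. One of the last two indices $k<n$ with $a_k\ne0$ has $s_k$ equal to the side of $V_n(x)$. For this $k$, the map $V_{k+1}$ is a restriction of $G_{k,a_k-1}$. By~(\ref{equ:factor}),
\[ V_n=G_{k,a_k-1}\circ G_{k+1}\circ\dots\circ G_{n-1}, \]
where the factors $G_j$ are absent if $k=n-1$. Along the orbit of $x$, every factor is a regular step with image near level $n$. There are at most $R_0$ factors, so $\cD V_n(x)\preceq1$.

Let $x\in I_{n+1}$, and let $k<n$ be the last index with $a_k\ne0$. Then $C_n=V_k\circ G_{k,a_k-1}$. The map $G_{k,a_k-1}$ sends $x$ into $J_k$, so it is a regular step at $x$. The map $V_k$ has just been treated.
\end{proof}

\begin{lem}\label{lem:lower}
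The following intervals have log-length $\succeq1$: the interval $J_n$, the gaps of level $n$, their pieces, $V_n^{-1}F_n$ and $V_n^{-1}B_n$. The same holds for $C_k(J_m)$ if $a_k\ne0$, $m\ge k+2$, and $|k-n|$ and $|m-n|$ are bounded.
\end{lem}
\begin{proof}
Let $X$ be an interval on one side of $0$. Suppose that a bounded number of branches of the maps $g_i$, with $|i-n|$ bounded, take $X$ over an interval $Y$ near level $n$, and that the intermediate images lie in the intervals $J_i$. Then $\|X\|\succeq\|Y\|$ by Lemma~\ref{lem:lip}. By Lemma~\ref{lem:space}, every $I_i$ with $|i-n|$ bounded contains such a $Y$ with $\|Y\|\succeq1$.

This gives $\|J_n\|\succeq1$. If $a_i\ne0$, then by~(\ref{equ:gaps}) the gap $B_{i+1}$ has a piece mapped onto $I_{i+1}$, and $F_{i+1}$ has a piece mapped onto $J_i$. If $a_i=0$, each gap of level $i+1$ is mapped onto the gap of level $i$ with the same name. Runs of zeros are bounded, so $\|B_n\|\succeq1$ and $\|F_n\|\succeq1$.

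Next, for $a_i\ne0$ the gap $M_{i+1}$ has a piece mapped onto $F_i$. So $\|M_n\|\succeq1$ in the same way. The bounds for all pieces, and for $V_n^{-1}F_n$ and $V_n^{-1}B_n$, follow.

Finally, by~(\ref{equ:branches}), the interval $C_k(J_m)\subset J_k$ is mapped onto $I_m$ by
\[ V_{m-1}^{b_{m-1}}\circ V_{m-2}^{a_{m-2}}\circ\dots\circ V_k^{a_k}. \qedhere \]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounds}.}

\paragraph{An inequality for the widths.}
Choose $k$ with $a_k\ne0$ and $n-A-2\le k\le n-2$. Then $C_k(I_n)\subset J_k$. Let $\psi:I_k\to f(I_{k+1})$ be the inverse of $f^{p_k-1}$. Since $\|B_k\|\succeq1$, Lemma~\ref{lem:koebe} shows that the ratio of any two values of $\dot\psi$ on $J_k$ is $\preceq1$.

Let $x$ be any of the four endpoints of $I_n$ and $I_{n+1}$, and put $X=C_k((0,x))$. Then $\xi(x)=|\psi(X)|$, and $\|X\|\preceq1$ because $X\subset J_k$. On the other hand, $(0,x)$ contains some $J_m$ with $n<m\le n+1+R_0$. So $\|X\|\succeq1$ by Lemma~\ref{lem:lower}. Therefore, for any two of the four endpoints,
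\begin{equation}\label{equ:four}
\xi(x)/\xi(x')\preceq1 .
\end{equation}
We take logarithms and use~(\ref{equ:xi}). For some bounded $R$ and all large $n$,
\[ w_n\le2R\log(2+w_{n,R})+2R\,w_{n,R}/\ell . \]
Put $\epsilon=\frac12(A+1)^{-R}$ and $\ell_1=4R/\epsilon$. For $\ell\ge\ell_1$ we obtain
\begin{equation}\label{equ:close}
w_n\le\epsilon\,w_{n,R}+K_1,
\end{equation}
where $K_1$ depends only on $A$.

\paragraph{Solving the inequality.}
The right-hand side of~(\ref{equ:close}) involves later levels, so we need a crude bound on the growth of $w_n$. Each component of $I_{n+1}\setminus\{0\}$ contains some $J_m$ with $m\le n+1+R_0$. This $J_m$ is a cylinder of length at most $(A+1)^{m+1}$, and $f$ is Lipschitz. Hence $w_n\le K_f(A+1)^n$, with a constant $K_f$ depending on $f$.

Let $S_n=\max_{k\le n}w_k$. By~(\ref{equ:close}), $S_n\le\epsilon S_{n+R}+K_f'$ for all $n$, with another constant $K_f'$. Iterating gives
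\[ S_n\le\epsilon^jS_{n+jR}+2K'_f\le2^{-j}K_f(A+1)^n+2K_f' \]
for every $j$. Thus $\sup_nw_n<\infty$. We may now take the upper limit in~(\ref{equ:close}), and get $\limsup w_n\le2K_1$.

Consequently, for $n\ge n_0(f)$, every relation $\preceq$ in this section holds with a constant depending only on $A$. The first claim of Proposition~\ref{prop:bounds} follows from Lemma~\ref{lem:lower} and the bound on $w_n$. The second follows from~(\ref{equ:four}), since $\xi(x)/|x|^\ell$ has a positive limit at $0$. \qed

\section{Fibonacci coverings}

The Fibonacci coverings of~\cite{univ,drift} correspond to $a_n=1$ and $b_n=0$ for all $n$ in~(\ref{equ:words}), which Definition~\ref{defi:adm} excludes. In that case $V_{n+1}=C_n$, and the factorization~(\ref{equ:factor}) is lost. The branch $V_n$ is still a regular step on one half of $J_n$, but the proof of Lemma~\ref{lem:lip} gives nothing on the other half. This agrees with the finite limit of the drift found in~\cite{drift}.

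The Fibonacci word has frequency $\rho=(3-\sqrt5)/2$, and the admissible sequence $0,2,0,2,\dots$ produces the same $\rho$. The two coverings thus have the same minimal set $\Omega_\rho$, and differ combinatorially only in which of its points is critical. For the second one the drift tends to infinity, by Theorem~\ref{theo:drift}. So the finiteness of the limit drift is due to the position of the critical point, and is not forced by the golden mean or by the absence of turning points.

Our argument does not determine the sign of the drift of the Fibonacci covering itself. We have not computed $\ell_0$, and the method gives no information about coverings with a single cubic critical point.

\end{document}
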